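\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{plain}
\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Small Boundary Property and the Radius of Comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
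We prove that a free action of a countably infinite abelian group $G$ on a compact metric space $X$ has the small boundary property if and only if $C(X)\rtimes G$ has radius of comparison zero. No minimality is assumed. It follows that $\cZ$-stability of the crossed product implies almost finiteness of the action, and that uniform property $\Gamma$ of $(C(X)\subseteq C(X)\rtimes G)$ depends only on the ambient $C^*$-algebra. The main new step is that Cuntz comparison in the crossed product forces the marker property, which holds automatically for minimal actions but fails for free actions in general. We also exhibit a free action of mean dimension zero whose crossed product has infinite radius of comparison.
\end{abstract}

\maketitle

\section{Introduction}

Kerr introduced almost finiteness as a dynamical counterpart of $\cZ$-stability, and showed that almost finite free minimal actions of infinite amenable groups have $\cZ$-stable crossed products \cite{Kerr}. Kerr and Szab\'o split almost finiteness of a free action into dynamical comparison and the small boundary property \cite{KS}. Kopsacheilis, Liao, Tikuisis and Vaccaro then proved that, for all free actions, the small boundary property is equivalent to uniform property $\Gamma$ of the Cartan pair $(C(X)\subseteq C(X)\rtimes G)$ \cite{KLTV}. The question behind their work is whether the Cartan subalgebra can be forgotten. Does the crossed product alone see the small boundary property? In particular, does $\cZ$-stability imply almost finiteness? See also \cite{ENC} and \cite[Conjecture~1.0.1]{Gardella}.

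Uniform property $\Gamma$ of the ambient algebra is too weak for this purpose, as it also holds for minimal homeomorphisms of positive mean dimension \cite{Vaccaro}. Comparison has turned out to be the right tool. After the examples of Giol and Kerr \cite{GK} and the estimates of Niu \cite{Niu} and Hirshberg--Phillips \cite{HP}, a recent preprint of OpenAI proves the Phillips--Toms formula
\begin{equation}\label{eq:PT}
\rc(C(X)\rtimes G)=\tfrac12\mdim(G\curvearrowright X)
\end{equation}
for minimal $\Z$-actions \cite{OAI1}. Elliott and Niu extended it to free minimal actions with the uniform Rokhlin property and Cuntz comparison of open sets \cite{EN}. For these actions mean dimension zero is equivalent to the small boundary property, so the questions above have positive answers.

This route starts from Rokhlin towers, and these are built from \emph{markers}: open sets which meet every orbit and have many disjoint translates. In a free minimal system every small enough nonempty open set is a marker. In a general free system markers need not exist, because of obstructions of Borsuk--Ulam type \cite{TTY,Shi}. They can be missing even when the action is isometric \cite{DL}, and then mean dimension zero no longer implies the small boundary property. Our main result shows that, for abelian groups, the crossed product detects these obstructions too.

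\begin{thmIntro}[Theorem~\ref{thm:main}]\label{thmA}
Let $X$ be a compact metric space, let $G$ be a countably infinite abelian group and let $\alpha\colon G\curvearrowright X$ be a free action. The following are equivalent:
\begin{enumerate}
\item $\alpha$ has the small boundary property.
\item $\alpha$ is almost finite.
\item $(C(X)\subseteq C(X)\rtimes_\alpha G)$ has uniform property $\Gamma$.
\item $\rc(C(X)\rtimes_\alpha G)=0$.
\end{enumerate}
\end{thmIntro}\begin{corIntro}[Corollary~\ref{cor:Z}]\label{corB}
Let $\alpha\colon G\curvearrowright X$ be as in Theorem~\ref{thmA}. If $C(X)\rtimes_\alpha G$ is $\cZ$-stable, then $\alpha$ is almost finite. In particular, every homeomorphism of a compact metric space whose crossed product is $\cZ$-stable is aperiodic and has the small boundary property.
\end{corIntro}

As far as we know, these statements are new already for $G=\Z$. Without minimality, $\cZ$-stability cannot be added to the list in Theorem~\ref{thmA} (Remark~\ref{rem:Z}). Mean dimension zero cannot be added either, and \eqref{eq:PT} fails as badly as possible.

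\begin{thmIntro}[Proposition~\ref{prop:example}]\label{thmC}
There is a free isometric action of $G=\bigoplus_{\mathbb N}\Z/2\Z$ on a compact metric space $X$ such that $\mdim(G\curvearrowright X)=0$ and $\rc(C(X)\rtimes G)=\infty$.
\end{thmIntro}

The heart of the paper is the implication (4)$\Rightarrow$(1) of Theorem~\ref{thmA}, and its new ingredient is that radius of comparison zero implies the marker property (Theorem~\ref{thm:marker}). The idea is to apply comparison to elements of the group algebra $C^*(G)=C(\widehat G)$, and to read the outcome in the Koopman representations. A narrow bump function at the trivial character is Cuntz-below a wider bump function at any other character $\chi$. An operator implementing this subequivalence sends the constant function $1$ to a continuous approximate eigenfunction with eigenvalue $\chi$, and this function is nonzero in $L^2(\mu)$ for every invariant measure $\mu$. The places where its phase is close to $1$ form a marker. This reverses the passage from markers to band-limited signals used in the embedding theory of \cite{GQT}. Torsion groups need an iteration of the argument, followed by obstruction theory on a torus.

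With markers in hand, a theorem of Naryshkin \cite{Nar} supplies towers. We then show that the mean dimension vanishes. This step adapts the method of \cite{OAI1,EN} to non-minimal actions, and it uses the compression theorem of \cite{OAI2} as a black box. The implication (2)$\Rightarrow$(4) follows the pattern of \cite{Kerr,Niu}.

We do not settle the problem for general amenable groups. Commutativity is used both to produce markers and to turn them into towers, and the second of these steps is open in general even for minimal actions.

\subsection*{Summary of the paper}
Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:marker} we derive the marker property from comparison. In Section~\ref{sec:towers} we pass from towers and comparison to the small boundary property. Section~\ref{sec:main} contains the converse implication and the proofs of Theorem~\ref{thmA}, Corollary~\ref{corB} and Theorem~\ref{thmC}.

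\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a countably infinite abelian group, written multiplicatively with unit $e$, and it acts freely on a nonempty compact metric space $X$. We write $M_G(X)$ for the set of invariant Borel probability measures.

\subsection{The crossed product}
Let $A=C(X)\rtimes G$, with unitaries $u_g$ satisfying $u_gfu_g^*=f\circ g^{-1}$. Let $A_0$ be the dense $^*$-subalgebra of finite sums $\sum_g f_gu_g$. By freeness, the tracial states of $A$ are precisely the maps $\tau_\mu(\sum_g f_gu_g)=\int f_e\,d\mu$ with $\mu\in M_G(X)$. We extend them to $M_n(A)$ using the unnormalized matrix trace. For $a\in M_n(A)_+$ we put $d_\mu(a)=\lim_k\tau_\mu(a^{1/k})$, and we write $\precsim$ for Cuntz subequivalence.

The \emph{radius of comparison} $\rc(A)$ is the infimum of all $r>0$ such that $a\precsim b$ whenever $a,b$ are positive matrices over $A$ with $d_\mu(a)+r<d_\mu(b)$ for all $\mu$ \cite{Toms}. Thus $\rc(A)=0$ means that
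\begin{equation}\label{eq:rc}
\inf_{\mu\in M_G(X)}\big(d_\mu(b)-d_\mu(a)\big)>0\quad\Longrightarrow\quad a\precsim b.
\end{equation}

We use two families of representations of $A$. For $x\in X$, the \emph{orbit representation} on $\ell^2(G)$ is given by $\pi_x(f)\delta_h=f(hx)\delta_h$ and $\pi_x(u_g)\delta_h=\delta_{gh}$. For $\mu\in M_G(X)$, the \emph{Koopman representation} on $L^2(\mu)$ is given by $\kappa_\mu(f)\xi=f\xi$ and $\kappa_\mu(u_g)\xi=\xi\circ g^{-1}$. For $y=\sum_g f_gu_g\in A_0$, the vector $\kappa_\mu(y)1$ is represented by the continuous function
\[
y\cdot1\coloneqq\sum_g f_g,
\]
which does not depend on $\mu$.

\subsection{Dynamics}
A finite set $W\subseteq G$ is \emph{$(K,\e)$-invariant} if $|KW\triangle W|<\e|W|$. A statement holds for \emph{sufficiently invariant} $W$ if it holds for all $(K,\e)$-invariant $W$, for some finite $K$ and some $\e>0$. A finite set $F$ is a \emph{tile} if $G=\bigsqcup_{\lambda\in\Lambda}\lambda F$ for some $\Lambda\subseteq G$. Boxes in finitely generated subgroups provide arbitrarily invariant tiles containing any given finite set.

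The following consequences of the compactness of $M_G(X)$ are used freely; see \cite[Section~3]{KS}.
\begin{itemize}
\item An open set $U$ meets every orbit if and only if $\mu(U)>0$ for all $\mu$, and then $\inf_\mu\mu(U)>0$.
\item If $U$ is open and $\mu(U)>c$ for all $\mu$, then the same is true of some open set whose closure lies in $U$.
\item If $Y$ is closed and $\mu(Y)<\e$ for all $\mu$, then the same is true of a closed neighbourhood of $Y$. Moreover $|\{h\in W:hx\in Y\}|\le\e|W|$ for all $x\in X$ and all sufficiently invariant $W$.
\end{itemize}

An \emph{open castle} is a finite family $\{(V_i,S_i)\}_i$ of open sets $V_i\subseteq X$ and finite \emph{shapes} $S_i\subseteq G$ whose \emph{levels} $sV_i$, $s\in S_i$, are pairwise disjoint. The action has
\begin{itemize}
\item the \emph{marker property} if for every finite $F\subseteq G\setminus\{e\}$ there is an open set $V$ which meets every orbit and satisfies $V\cap gV=\emptyset$ for all $g\in F$;
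\item the \emph{uniform Rokhlin property} (URP) if for every $\e>0$ there are open castles with arbitrarily invariant shapes whose levels have total measure more than $1-\e$ for all $\mu\in M_G(X)$;
\item the \emph{small boundary property} if $X$ has a basis of open sets whose boundaries are null for all $\mu\in M_G(X)$.
\end{itemize}
For dynamical comparison and almost finiteness we refer to \cite[Definitions~3.2 and~8.2]{Kerr}, and for uniform property $\Gamma$ of a pair to \cite{KLTV}.

\begin{thm}[{Kerr--Szab\'o \cite[Theorems~5.5, 5.6 and~6.1]{KS}}]\label{thm:KS}
The following are equivalent:
\begin{enumerate}
\item The action has the small boundary property.
\item For all $\delta,\e>0$ there are finitely many pairwise disjoint open sets of diameter at most $\delta$ whose union has measure more than $1-\e$ for all $\mu\in M_G(X)$.
\item The action has the URP, witnessed by castles whose levels have arbitrarily small diameter.
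\end{enumerate}
Moreover, the action is almost finite if and only if it has both the small boundary property and dynamical comparison.
\end{thm}

\begin{thm}[{Naryshkin \cite{Nar}}]\label{thm:Nar}
A free action of a countably infinite abelian group on a compact metric space with the marker property has the URP and dynamical comparison.
\end{thm}

\begin{lemma}\label{lem:tower}
Suppose that the action has the URP. For every tile $F$ and every $\e\in(0,1)$ there is an open set $B$ such that the sets $gB$, $g\in F$, are pairwise disjoint and $\mu(FB)>1-\e$ for all $\mu\in M_G(X)$. In particular, the action has the marker property.
\end{lemma}

\begin{proof}
Write $G=\bigsqcup_{\lambda\in\Lambda}\lambda F$. The sets $\lambda F$ contained in a finite set $S$ cover $\{s\in S:FF^{-1}s\subseteq S\}$. Choose a castle $\{(V_i,S_i)\}_i$ of measure more than $1-\e/2$ whose shapes are so invariant that these sets cover at least $(1-\e/2)|S_i|$ points of $S_i$. Let $B$ be the union of the sets $\lambda V_i$ with $\lambda F\subseteq S_i$. Since $G$ is abelian, $gB$ is a union of levels $\lambda gV_i$, and the first assertion follows. For the second, note that $B$ meets every orbit and that $F$ may contain $e$ and any given finite set.
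\end{proof}

For a finite open cover $\cU$, let $\cD(\cU)+1$ be the least multiplicity of a finite open refinement. For finite $W\subseteq G$ put $\cU^W=\bigvee_{h\in W}h^{-1}\cU$. The function $W\mapsto\cD(\cU^W)$ is subadditive and translation invariant, so $\cD(\cU^W)/|W|$ converges to a limit $\mdim(\cU)$ as $W$ becomes more invariant. The \emph{mean dimension} of the action is $\sup_\cU\mdim(\cU)$ \cite{LW}. We also recall that $\cD(\cU)\le c$ if there is a continuous map from $X$ to a polyhedron of dimension at most $c$ such that each point of the image has a neighbourhood whose preimage lies in a member of $\cU$.

\section{Comparison and the marker property}\label{sec:marker}

We identify $C^*(G)\subseteq A$ with $C(\widehat G)$, in such a way that $u_g^*$ is the function $\gamma\mapsto\gamma(g)$. Every $\tau_\mu$ restricts to the Haar measure of $\widehat G$, which has no atoms because $G$ is infinite. Comparison enters this section only through the following observation.

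\begin{lemma}\label{lem:section}
Suppose that $\rc(A)=0$, and let $b\in A_+$ satisfy $\inf_\mu d_\mu(b)>0$. Then there is $v\in A_0$ such that
\[
\|\kappa_\mu(b^{1/2}v)1\|^2>\tfrac12,\qquad\mu\in M_G(X).
\]
\end{lemma}

\begin{proof}
Choose $a\in C(\widehat G)_+$ which equals $1$ at the trivial character and whose support has Haar measure less than $\inf_\mu d_\mu(b)$. Then $a\precsim b$ by \eqref{eq:rc}, so there is $v\in A_0$ with $\|v^*bv-a\|<1/2$. The vector $1\in L^2(\mu)$ is fixed by every $\kappa_\mu(u_g)$, hence $\kappa_\mu(a)1=1$. Therefore $\langle\kappa_\mu(v^*bv)1,1\rangle>1/2$.
\end{proof}

\subsection{Approximate eigenfunctions}

\begin{lemma}\label{lem:eigen}
Suppose that $\rc(A)=0$. Let $\chi\in\widehat G$, let $E\subseteq G$ be finite and nonempty, and let $\delta>0$. Then there is $\eta\in C(X)$ such that the open set
\[
\Omega=\{x\in X:|\eta(gx)-\chi(g)\eta(x)|<\delta|\eta(x)|\text{ for all }g\in E\}
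\]
meets every orbit.
\end{lemma}

\begin{proof}
Choose $\theta\in(0,1)$ with $9|E|\theta^2<\delta^2(1-\theta)^2$. Let $b\in C(\widehat G)_+$ be nonzero and supported in $\{\gamma:|\gamma(g)-\chi(g)|<\theta\text{ for all }g\in E\}$. Then $d_\mu(b)$ is positive and independent of $\mu$. Take $v$ as in Lemma~\ref{lem:section} and put $\xi_\mu=\kappa_\mu(b^{1/2}v)1$. By the choice of the support of $b$,
\[
\|\xi_\mu\circ g-\chi(g)\xi_\mu\|\le\theta\|\xi_\mu\|,\qquad g\in E.
\]
Pick $y\in A_0$ with $\|y-b^{1/2}v\|<\theta/2$, and set $\eta=y\cdot1$. Since $\|\xi_\mu\|>1/2$, we have $\|\eta-\xi_\mu\|\le\theta\|\xi_\mu\|$ in $L^2(\mu)$. Hence $\|\eta\|\ge(1-\theta)\|\xi_\mu\|$ and $\|\eta\circ g-\chi(g)\eta\|\le3\theta\|\xi_\mu\|$ for $g\in E$. It follows that
\[
\int\sum_{g\in E}|\eta(gx)-\chi(g)\eta(x)|^2\,d\mu(x)<\delta^2\int|\eta(x)|^2\,d\mu(x).
\]
Thus $\mu(\Omega)>0$ for every $\mu\in M_G(X)$.
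\end{proof}

\begin{lemma}\label{lem:phase}
Suppose that $\rc(A)=0$. Let $\chi\in\widehat G$ have infinite image, and let $F\subseteq G$ be a finite set with $\chi(g)\ne1$ for all $g\in F$. Then there is an open set $U$ which meets every orbit and satisfies $U\cap gU=\emptyset$ for all $g\in F$.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1/2)$ with $8\delta\le|\chi(g)-1|$ for all $g\in F$. As $\chi(G)$ is dense in $\T$, there is a finite $H\subseteq G$ such that every point of $\T$ is at distance less than $\delta$ from $\chi(H)$. Let $\eta$ and $\Omega$ be given by Lemma~\ref{lem:eigen} for $E=H\cup FH$. The function $\eta$ does not vanish on $\Omega$. Put
\[
U=\bigcup_{h\in H}h\Big\{x\in\Omega:\Big|\chi(h)\frac{\eta(x)}{|\eta(x)|}-1\Big|<\delta\Big\}.
\]
This set is open, and it meets every orbit by the choice of $H$.

Let $y=hx\in U$, with $h$ and $x$ as in the definition. For $g\in F\cup\{e\}$ we have
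\[
\big|\eta(gy)-\chi(g)|\eta(x)|\big|<2\delta|\eta(x)|.
\]
So $\eta(gy)\ne0$, and the phase $\eta(gy)/|\eta(gy)|$ is at distance less than $4\delta$ from $\chi(g)$. Taking $g=e$ shows that the phase of $\eta$ is at distance less than $4\delta$ from $1$ everywhere on $U$. If $y$ and $gy$ both belonged to $U$ for some $g\in F$, we would get $|\chi(g)-1|<8\delta$, a contradiction.
\end{proof}

\subsection{Finite subgroups}
A torsion group need not have characters with large image. On the other hand, eigenfunctions of a finite subgroup can be produced exactly, and each one can be placed inside the support of the previous one.

\begin{lemma}\label{lem:torus}
Suppose that $\rc(A)=0$. Let $F\le G$ be a finite subgroup, and let $\chi_1,\dots,\chi_\ell$ be characters of $F$. Then there are an $F$-invariant open set $\Omega$ meeting every $G$-orbit and a continuous map $\Phi\colon\Omega\to\T^\ell$ such that
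\[
\Phi(gx)=(\chi_1(g),\dots,\chi_\ell(g))\,\Phi(x),\qquad g\in F,\ x\in\Omega.
\]
\end{lemma}

\begin{proof}
Set $\eta_0=1$. We construct $\eta_1,\dots,\eta_\ell\in C(X)$ such that $\eta_j\circ g=\chi_j(g)\eta_j$ for $g\in F$, and such that $\{\eta_j\ne0\}$ meets every $G$-orbit and is contained in $\{\eta_{j-1}\ne0\}$.

Suppose that $\eta_{j-1}$ has been found. The function $\varphi=|\eta_{j-1}|$ is $F$-invariant, so it commutes with the projection $p=|F|^{-1}\sum_{g\in F}\chi_j(g)u_g$. The positive element $b=\varphi^2p$ satisfies
\[
d_\mu(b)=\mu(\{\varphi>0\})/|F|,
\]
and this is bounded away from zero. Take $v$ as in Lemma~\ref{lem:section}, and put $\eta_j=(\varphi pv)\cdot1$. This function transforms according to $\chi_j$ and vanishes wherever $\varphi$ does. It is nonzero in $L^2(\mu)$ for every $\mu$, so $\{\eta_j\ne0\}$ meets every $G$-orbit.

Now take $\Omega=\{\eta_\ell\ne0\}$ and $\Phi=(\eta_j/|\eta_j|)_{j=1}^\ell$.
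\end{proof}

\begin{thm}\label{thm:marker}
Let $G\curvearrowright X$ be a free action of a countably infinite abelian group on a compact metric space. If $\rc(C(X)\rtimes G)=0$, then the action has the marker property.
\end{thm}

\begin{proof}
Suppose first that $G$ has an element $t$ of infinite order, and let $F_0\subseteq G\setminus\{e\}$ be finite. By freeness and compactness, $X$ has an open cover $O_1,\dots,O_M$ with $O_i\cap gO_i=\emptyset$ for all $i$ and all $g\in F_0$. Since $\T$ is divisible, there is $\chi\in\widehat G$ such that $\chi(t)$ has infinite order. Choose powers $t_1,\dots,t_M$ of $t$, one after the other, so that $\chi$ does not take the value $1$ on
\[
F=\{t_i^{-1}gt_j:g\in F_0,\ i\ne j\}.
\]
This is possible because each step excludes only finitely many values of $\chi(t_j)$. Let $U$ be given by Lemma~\ref{lem:phase}, and put
\[
V=\bigcup_{i=1}^Mt_i(U\cap O_i).
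\]
Then $V$ is open and meets every orbit. Suppose that $t_ix=gt_jy$ with $g\in F_0$, $x\in U\cap O_i$ and $y\in U\cap O_j$. If $i=j$, then $x\in O_i\cap gO_i$. If $i\ne j$, then $x\in U\cap t_i^{-1}gt_jU$. Both sets are empty, so $V\cap gV=\emptyset$ for all $g\in F_0$.

Suppose now that $G$ is a torsion group. It is enough to find a marker for $F_0\setminus\{e\}$, where $F_0$ is a finite subgroup. As $G$ is infinite, there is a finite subgroup $F\supseteq F_0$ with $[F:F_0]>\log_2|F|$. Writing $F$ as a product of nontrivial cyclic groups, we obtain $\ell<[F:F_0]$ characters which separate its points. Through these characters $F$ acts freely on $\T^\ell$ by translations, and $\T^\ell$ becomes a free $F$-CW complex of dimension $\ell$.

Let $\Delta$ be the simplicial complex with vertex set $F$ whose simplices are the nonempty sets meeting each coset of $F_0$ at most once. The group $F$ acts on $\Delta$ by translation. This complex is the join of $[F:F_0]\ge\ell+1$ nonempty discrete sets, so it is $(\ell-1)$-connected. Extending over one orbit of cells at a time, we obtain an $F$-equivariant continuous map $w\colon\T^\ell\to\Delta$.

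Take $\Omega$ and $\Phi$ from Lemma~\ref{lem:torus}, and let $V$ be the open set of all $x\in\Omega$ such that the barycentric coordinate of $w(\Phi(x))$ at $e$ is positive. For $x\in\Omega$ and $g\in F$, we have $gx\in V$ if and only if $g^{-1}$ lies in the support of $w(\Phi(x))$. This support is nonempty, so $V$ meets every $F$-orbit in $\Omega$, and hence every $G$-orbit. It contains at most one element of $F_0$, so $V\cap gV=\emptyset$ for $g\in F_0\setminus\{e\}$.
\end{proof}

\section{From towers to small boundaries}\label{sec:towers}

\subsection{Two topological inputs}
Let $Q=[-1,1]^3$. The next statement is the case $p=1$, $a=1/20$ of \cite[Theorem~1.3]{OAI2}, which is restated as \cite[Theorem~3.1]{EN}.

\begin{thm}[OpenAI]\label{thm:compression}
There are a smoothly embedded two-torus $L$ in the interior of $Q$ and a complex line bundle $\mathcal H\subseteq L\times\C^2$ with the following property.

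Let $Y$ be a compact metric space and let $f=(f_\nu)_{\nu=1}^n\colon Y\to Q^n$ be continuous. Let $T_f$ be the set of all $(y,z)\in Y\times([-2,2]^3)^n$ such that $z_\nu\ne0$ for at most $n/20$ indices $\nu$, and $f_\nu(y)-z_\nu\in L$ for all $\nu$. Let $\mathcal E_f$ be the bundle over $T_f$ with fibres $\bigoplus_\nu\mathcal H_{f_\nu(y)-z_\nu}$. Suppose that $\mathcal E_f$ embeds in a trivial bundle of rank less than $2n$. Then there are $u\ge1$ and a continuous map $\Theta\colon Y^u\to(Q^n)^u$ such that, for every $\mathbf y=(y_1,\dots,y_u)$,
\begin{enumerate}
\item $\Theta_{i,\nu}(\mathbf y)=f_\nu(y_i)$ whenever $f_\nu(y_i)\in\partial Q$;
\item $\Theta_{i,\nu}(\mathbf y)\in\partial Q$ for at least $un/160$ pairs $(i,\nu)$.
\end{enumerate}
\end{thm}

The second input translates between covers and cubes. We view a point of a finite simplicial complex as its vector of barycentric coordinates, and its \emph{support} is the set of vertices with positive coordinate.

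\begin{lemma}[{\cite[Lemmas~4.2 and~4.3]{EN}, following \cite{OAI1}}]\label{lem:packets}
Let $\mathcal V$ be a finite open cover of $X$, and put $k=\lfloor(\cD(\mathcal V)+1)/4\rfloor$. There are a finite simplicial complex $S$ of dimension at most $\cD(\mathcal V)$, a continuous map $\psi\colon X\to S$ and continuous maps $p_1,\dots,p_k\colon S\to Q$ such that:
\begin{enumerate}
\item For each vertex $w$, the set $\{x:\psi_w(x)>0\}$ lies in a member of $\mathcal V$.
\item Let $y\colon Y\to S$ and $v_1,\dots,v_k\colon Y\to Q$ be continuous maps on a compact metric space, with $v_j(z)=p_j(y(z))$ whenever $p_j(y(z))\in\partial Q$. Then there is a continuous $\tilde y\colon Y\to S$ such that, for all $z$, the support of $\tilde y(z)$ is contained in that of $y(z)$ and has at most $\cD(\mathcal V)+1-|\{j:v_j(z)\in\partial Q\}|$ elements.
\end{enumerate}
\end{lemma}

\subsection{Vanishing of mean dimension}
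For minimal actions the following proposition is contained in \cite[Theorem~1.2]{EN}, and we follow the same strategy. Commutativity simplifies the bookkeeping: each cell of a fixed tiling of $G$ contains at most one base point of a tower of the same shape.

\begin{prop}\label{prop:mdim}
If the action has the URP and $\rc(A)=0$, then its mean dimension is zero.
\end{prop}

\begin{proof}
Suppose that $m\coloneqq\mdim(\cU)>0$ for some finite open cover $\cU$. Put
\[
\e=\frac{m}{20000\,(1+m+|\cU|)}.
\]
Choose a tile $F\ni e$ such that $|F|\ge1/\e$ and such that $m_F\coloneqq\cD(\cU^F)$ satisfies $|m_F-m|F||\le\e|F|$. Write $G=\bigsqcup_{\lambda\in\Lambda}\lambda F$, and call the sets $\lambda F$ \emph{cells}. Apply Lemma~\ref{lem:packets} to $\cU^F$ to obtain $k$, $S$, $\psi$ and $p_1,\dots,p_k$. Then
\begin{equation}\label{eq:k}
5\le m|F|/5\le k\le m|F|.
\end{equation}

Let $B$ be given by Lemma~\ref{lem:tower}. Choose an open set $B_0$ with $\overline{B_0}\subseteq B$ and $\mu(FB_0)>1-\e$ for all $\mu$. Choose continuous functions $\rho,\varphi,\sigma,\omega\colon X\to[0,1]$ such that
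\begin{itemize}
\item $\{\rho>0\}=B_0$ and $\varphi=1$ on $\overline{B_0}$;
\item $\sigma=1$ on $\{\varphi>0\}$ and $\sigma=0$ off $B$;
\item $\omega=1$ off $FB_0$, and the closed support of $\omega$ has measure less than $\e$ for all $\mu$.
\end{itemize}
Observe that
\begin{equation}\label{eq:cell}
\text{for each $x\in X$, each cell contains at most one $g$ with $gx\in B$.}
\end{equation}
Indeed, if $\lambda sx$ and $\lambda s'x$ belong to $B$ with $s,s'\in F$, then $\lambda ss'x\in s'B\cap sB$.

\smallskip\noindent\emph{Step 1: the elements to be compared.}
Let $v_0=(1,1,1)\in\partial Q$. Extend the projections onto the fibres of $\mathcal H$ to a neighbourhood of $L$ and multiply by a cut-off function. This gives a continuous map $P\colon Q\to M_2(\C)_+$ with values of rank at most one, such that $P(v_0)=0$ and $P(y)$ is the projection onto $\mathcal H_y$ for $y\in L$. For $j=1,\dots,k$ put
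\[
f_j(x)=(1-\varphi(x))v_0+\varphi(x)\,p_j(\psi(x))\in Q.
\]
Let $r=\lceil3k/2\rceil\le8k/5$, and define
\[
a=\operatorname{diag}(P\circ f_1,\dots,P\circ f_k)\in M_{2k}(C(X)),\qquad b=\varphi\otimes1_r\in M_r(C(X)).
\]
For all $\mu$ we have $d_\mu(a)\le k\mu(B)\le k/|F|$ and $d_\mu(b)\ge r\mu(B_0)\ge3k(1-\e)/(2|F|)$. By \eqref{eq:rc} there is an $r\times2k$ matrix $v$ over $A_0$ with
\begin{equation}\label{eq:witness}
\|v^*bv-a\|<1/4.
\end{equation}
Let $K\subseteq G$ be a finite set containing all group elements that occur in $v$.

Choose a tile $W$ so invariant that
\begin{itemize}
\item $W'=\{h\in W:FF^{-1}F^{-1}h\subseteq W\}$ has at least $(1-\e)|W|$ elements;
\item $|FF^{-1}KW|\le(1+\e)|W|$;
\item for every $x\in X$, at most $\e|W|$ elements $h\in W$ satisfy $\omega(hx)>0$.
\end{itemize}
Let $\Lambda^-$ index the cells contained in $W$, let $\Lambda^+$ index the cells meeting $KW$, and put $N=|\Lambda^-|$. Then
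\begin{equation}\label{eq:N}
(1-\e)|W|\le N|F|\le|W|,\qquad|\Lambda^+||F|\le(1+\e)|W|.
\end{equation}
For $\lambda\in\Lambda^-$ and $1\le j\le k$ define
\[
f_{\lambda,j}(x)=v_0+\sum_{g\in\lambda F}(f_j(gx)-v_0).
\]
By \eqref{eq:cell}, this equals $f_j(gx)$ if some $g\in\lambda F$ has $gx\in B$, and it equals $v_0$ otherwise. We obtain a continuous map $f=(f_{\lambda,j})\colon X\to Q^n$, where $n=kN$.

\smallskip\noindent\emph{Step 2: $\mathcal E_f$ embeds in a trivial bundle of rank less than $2n$.}
Choose $\delta>0$ such that $\|P(y)-P(y')\|\le1/4$ whenever $y,y'\in Q$ and $|y-y'|<\delta$. Let $\beta\colon\mathbb R^3\to[0,1]$ be continuous, with $\beta(0)=1$ and $\beta(z)=0$ for $|z|\ge\delta$. For $(x,z)\in T_f$ and a vector $\eta=(\eta_{\lambda,j})$ in the fibre of $\mathcal E_f$ over it, set
\[
\xi=\sum_{\lambda,j}\ \sum_{g\in\lambda F}\beta(z_{\lambda,j})\,\sigma(gx)\,\delta_g\otimes e_j\otimes\eta_{\lambda,j}\in\ell^2(W)\otimes\C^k\otimes\C^2.
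\]
Suppose that $\beta(z_{\lambda,j})>0$. Then $P(f_{\lambda,j}(x))$ is within $1/4$ of the projection onto the line $\mathcal H_{f_{\lambda,j}(x)-z_{\lambda,j}}$, which contains $\eta_{\lambda,j}$. In particular $f_{\lambda,j}(x)\ne v_0$, so $\varphi(gx)>0$ for some $g\in\lambda F$. For this $g$ we have $\sigma(gx)=1$ and $f_j(gx)=f_{\lambda,j}(x)$, and by \eqref{eq:cell} the other elements of the cell contribute nothing. Hence
\[
\|\xi\|^2=\sum_{\lambda,j}\beta(z_{\lambda,j})^2\|\eta_{\lambda,j}\|^2,\qquad\langle\pi_x(a)\xi,\xi\rangle\ge\tfrac34\|\xi\|^2.
\]
By \eqref{eq:witness}, the vector $\zeta=\pi_x(b^{1/2}v)\xi\in\ell^2(KW)\otimes\C^r$ satisfies $\|\zeta\|^2\ge\|\xi\|^2/2$. It vanishes at $g$ unless $gx\in B$, so it has at most one nonzero entry in each cell. Therefore
\[
\Phi_1(\eta)=\Big(\sum_{g\in\lambda F}\zeta(g)\Big)_{\lambda\in\Lambda^+}\in\C^{r|\Lambda^+|}
\]
has the same norm as $\zeta$. The map $\Phi_1$ is continuous on $\mathcal E_f$ and linear on fibres. If $\Phi_1(\eta)=0$, then $\beta(z_{\lambda,j})\eta_{\lambda,j}=0$ for all $\lambda$ and $j$.

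The vector $((1-\beta(z_{\lambda,j}))\eta_{\lambda,j})_{\lambda,j}\in\C^{2n}$ has at most $\ell=2\lfloor n/20\rfloor$ nonzero entries. Let $\Phi_2(\eta)\in\C^\ell$ be its image under a fixed $\ell\times2n$ Vandermonde matrix with distinct nodes. Any $\ell$ columns of this matrix are independent, so $\Phi_2(\eta)=0$ forces $(1-\beta(z_{\lambda,j}))\eta_{\lambda,j}=0$ for all $\lambda$ and $j$. Thus $\Phi_1\oplus\Phi_2$ is injective on fibres. By \eqref{eq:N}, its target has dimension
\[
r|\Lambda^+|+\ell\le\frac85\cdot\frac{1+\e}{1-\e}\,n+\frac n{10}<2n.
\]

\smallskip\noindent\emph{Step 3: a map of low dimension.}
Let $u$ and $\Theta\colon X^u\to(Q^n)^u$ be given by Theorem~\ref{thm:compression}. Fix $i\le u$, $\lambda\in\Lambda^-$ and $g\in\lambda F$. On the closed set of all $\mathbf x\in X^u$ with $gx_i\in\overline{B_0}$, we have $f_{\lambda,j}(x_i)=p_j(\psi(gx_i))$ for all $j$. So Lemma~\ref{lem:packets}(2) applies on this set to $y(\mathbf x)=\psi(gx_i)$ and $v_j=\Theta_{i,\lambda,j}$, and gives a map $\tilde y_{i,g}$ into $S$. The vector-valued function $\rho(gx_i)\,\tilde y_{i,g}(\mathbf x)$ extends by zero to a continuous function on $X^u$.

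Put $\omega_h(x)=\omega(hx)$ for $h\in W'$, and $\omega_h(x)=1$ for $h\in W\setminus W'$. Let $(\theta_U)_{U\in\cU}$ be a partition of unity subordinate to $\cU$. Define a continuous map from $X^u$ to a cube by
\[
\Psi(\mathbf x)=\Big(\big(\rho(gx_i)\,\tilde y_{i,g}(\mathbf x)\big)_{i,g},\ \big(\omega_h(x_i)\,\theta_U(hx_i)\big)_{i,h,U}\Big).
\]
Say that $\lambda\in\Lambda^-$ is \emph{full} for $x$ if $gx\in B_0$ for some $g\in\lambda F$. If $\omega_h(x)=0$, then $h\in W'$ and $hx\in FB_0$. So $h=sg$ with $s\in F$ and $gx\in B_0$. The cell of $g$ is contained in $FF^{-1}F^{-1}h\subseteq W$, and it is full for $x$. This has two consequences.

First, for all $\mathbf x$, $i$ and $h\in W$, there are $U\in\cU$ and a coordinate of $\Psi$ which is positive at $\mathbf x$, such that
\begin{equation}\label{eq:detect}
hx_i'\in U\text{ for every $\mathbf x'$ at which this coordinate is positive.}
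\end{equation}
If $\omega_h(x_i)>0$, take a positive coordinate $\omega_h(x_i)\theta_U(hx_i)$. Otherwise write $h=sg$ as above, and take a positive coordinate of $\rho(gx_i)\tilde y_{i,g}(\mathbf x)$. Wherever that coordinate is positive, $gx_i'$ lies in a fixed member of $\cU^F$ by Lemma~\ref{lem:packets}. Hence $sgx_i'$ lies in a fixed member of $\cU$.

Second, for each $x$ there are at most $2\e|W|$ elements $h\in W$ with $\omega_h(x)>0$. So at least $(1-2\e)|W|/|F|$ cells are full for $x$, and at most $2\e|W|/|F|$ elements of $\Lambda^-$ are not. Consequently at least $un/160-2\e ku|W|/|F|$ of the values $\Theta_{i,\lambda,j}(\mathbf x)\in\partial Q$ have $\lambda$ full for $x_i$. By \eqref{eq:cell} and Lemma~\ref{lem:packets}(2), the number of nonzero coordinates of $\Psi(\mathbf x)$ is at most
\[
uN(m_F+1)-\frac{un}{160}+\frac{2\e ku|W|}{|F|}+2\e|\cU|u|W|.
\]
Using \eqref{eq:k}, \eqref{eq:N} and the choice of $\e$, we bound this by
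\[
u|W|\Big(m-\frac{(1-\e)m}{800}+2\e(1+m+|\cU|)\Big)\le0.999\,m\,u|W|.
\]
Thus $\Psi$ takes values in a polyhedron of dimension at most $0.999\,mu|W|$.

\smallskip\noindent\emph{Step 4: the contradiction.}
Let $h_1,\dots,h_u\in G$. Applying \eqref{eq:detect} to the map $x\mapsto\Psi(h_1x,\dots,h_ux)$ gives
\[
\cD(\cU^{Wh_1\cup\dots\cup Wh_u})\le0.999\,m\,u|W|.
\]
Since $W$ is a tile, a sufficiently invariant set contains disjoint translates of $W$ covering all but an arbitrarily small fraction of it. Collect these translates in groups of $u$ and use subadditivity. This yields $m\le0.999\,m$, which is impossible.
\end{proof}

\subsection{Small boundaries}
For $\Z^d$-actions with the marker property the next lemma is due to Lindenstrauss and to Gutman--Lindenstrauss--Tsukamoto (see \cite{GLT}), and it is well known under the URP. We include the short proof to make clear that minimality plays no role.

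\begin{lemma}\label{lem:sbp}
If the action has the URP and mean dimension zero, then it has the small boundary property.
\end{lemma}

\begin{proof}
Let $\delta>0$ and $\e\in(0,1)$, and let $\cU$ be a finite open cover by sets of diameter at most $\delta$. Choose a tile $F$ such that $c\coloneqq\cD(\cU^F)+1\le\e|F|$. Take $B$ from Lemma~\ref{lem:tower}, and take $\psi\colon X\to S$ from Lemma~\ref{lem:packets} applied to $\cU^F$. Choose distinct numbers $t_g\in(0,1/c)$ for $g\in F$. For $g\in F$ and a nonempty set $I$ of vertices of $S$, put
\[
O_{g,I}=\{x\in B:\psi_w(x)>t_g\text{ for }w\in I,\ \psi_w(x)<t_g\text{ for }w\notin I\}.
\]
The open sets $gO_{g,I}$ are pairwise disjoint, and each lies in a member of $\cU$.

A point $\psi(x)$ has at most $c$ nonzero coordinates, and one of them is at least $1/c$. So a point $x\in B$ belongs to $\bigcup_IO_{g,I}$ unless $t_g$ is a coordinate of $\psi(x)$, and this happens for at most $c$ elements $g$. Therefore
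\[
\mu\Big(\bigsqcup_{g,I}gO_{g,I}\Big)\ge(|F|-c)\mu(B)>(1-\e)^2,\qquad\mu\in M_G(X).
\]
The conclusion follows from Theorem~\ref{thm:KS}.
\end{proof}

\section{Main result and consequences}\label{sec:main}

We first prove the converse direction. The argument is a version of those in \cite{Kerr,Niu} which avoids simplicity, and it works for every countably infinite amenable group.

\begin{prop}\label{prop:converse}
If the action is almost finite, then $\rc(A)=0$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:KS}, the action has the small boundary property and dynamical comparison. Let $a,b\in M_n(A)_+$ be contractions with $r\coloneqq\inf_\mu(d_\mu(b)-d_\mu(a))>0$. Fix $\e\in(0,1)$. We show that $(a-\e)_+\precsim b$.

Let $\phi_1\colon[0,1]\to[0,1]$ be continuous, with $\phi_1(0)=0$ and $\phi_1=1$ on $[\e/2,1]$. By compactness of $M_G(X)$, there are $\delta\in(0,\e)$ and a continuous $\phi_2\colon[0,1]\to[0,1]$ vanishing on $[0,\delta]$ such that
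\[
\tau_\mu(\phi_2(b))-\tau_\mu(\phi_1(a))>r/2,\qquad\mu\in M_G(X).
\]
For $c\in M_n(A)$, finite $T\subseteq G$ and $x\in X$, let $c_{T,x}$ be the compression of $\pi_x(c)$ to $\C^n\otimes\ell^2(T)$. Along a F{\o}lner sequence these compressions are asymptotically multiplicative in the normalized Hilbert--Schmidt norm, and every limit point of the functionals $c\mapsto\Tr(c_{T,x})/|T|$ is some $\tau_\mu$. Hence
\begin{equation}\label{eq:ranks}
\rank1_{(\delta,1]}(b_{T,x})-\rank1_{(\e/2,1]}(a_{T,x})>r|T|/2
\end{equation}
for all $x\in X$ and all sufficiently invariant $T$.

Choose $a',b'\in M_n(A_0)$ within $\delta/8$ of $a,b$, and let $K\ni e$ be a finite set containing all group elements that occur in them. For a castle $\{(V_i,S_i)\}_i$ put $T_i=\{s\in S_i:Ks\subseteq S_i\}$, and pick $x_i\in V_i$. By Theorem~\ref{thm:KS} we can choose the castle so that
\begin{itemize}
\item each $T_i$ satisfies \eqref{eq:ranks} and $|T_i|\ge4n/r$;
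\item $\mu(\bigsqcup_iT_iV_i)>1-r/(10n)$ for all $\mu$;
\item $\|c_{T_i,x}-c_{T_i,x_i}\|<\delta/8$ for $x\in V_i$ and $c\in\{a',b'\}$.
\end{itemize}
Write $a_i=a_{T_i,x_i}$ and $b_i=b_{T_i,x_i}$, and let $p_i=1_{(\e/2,1]}(a_i)$ and $q_i=1_{(\delta,1]}(b_i)$.

Let $\iota\colon\bigoplus_iC_0(V_i)\otimes M_{T_i}\to A$ be the embedding with $\iota(\beta\otimes e_{s,t})=u_s\beta u_t^*$. We use the same symbol for its matrix amplifications, and we omit the direct sum over $i$ from the notation. Given positive contractions $\beta_i\in C_c(V_i)$, put $h=\iota(\beta_i\otimes1)\in C(X)$. Since $KT_i\subseteq S_i$ and the levels are disjoint, $hch$ is the image under $\iota$ of the functions $x\mapsto\beta_i(x)^2c_{T_i,x}$, for $c\in\{a',b'\}$. It follows that
\begin{equation}\label{eq:cut}
\|hah-\iota(\beta_i^2\otimes a_i)\|<\delta/2,\qquad\|hbh-\iota(\beta_i^2\otimes b_i)\|<\delta/2.
\end{equation}

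Fix the $\beta_i$ so that $\mu(\{h<1\})<r/(10n)$ for all $\mu$. By \cite[Lemma~1.7]{Phillips} and \eqref{eq:cut},
\[
(a-\e)_+\precsim(hah-\e)_+\oplus((1-h)\otimes1_n)\precsim\iota(\beta_i\otimes p_i)\oplus((1-h)\otimes1_n).
\]
Now apply \eqref{eq:cut} to positive contractions $\tilde\beta_i\in C_c(V_i)$ which equal $1$ on the supports of the $\beta_i$. This gives
\[
\iota(\beta_i\otimes q_i)\precsim\big(\iota(\tilde\beta_i^2\otimes b_i)-\delta/2\big)_+\precsim b.
\]

Choose $R_i\subseteq T_i$ with $r|T_i|/(4n)\le|R_i|\le r|T_i|/(2n)$. Since $r\le n$, the open support of $\iota(\beta_i\otimes1_{R_i})\in C(X)$ has measure at least $\frac r{4n}\cdot\frac9{10}>\frac r{10n}$ for all $\mu$. Dynamical comparison and \cite[Lemma~12.3]{Kerr} give $1-h\precsim\iota(\beta_i\otimes1_{R_i})$. Finally, $\rank p_i+n|R_i|\le\rank q_i$ by \eqref{eq:ranks}, and so
\[
(a-\e)_+\precsim\iota(\beta_i\otimes p_i)\oplus\iota(\beta_i\otimes1_{R_i}\otimes1_n)\precsim\iota(\beta_i\otimes q_i)\precsim b.\qedhere
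\]
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a compact metric space, let $G$ be a countably infinite abelian group and let $\alpha\colon G\curvearrowright X$ be a free action. The following are equivalent:
\begin{enumerate}
\item $\alpha$ has the small boundary property.
\item $\alpha$ is almost finite.
\item $(C(X)\subseteq C(X)\rtimes_\alpha G)$ has uniform property $\Gamma$.
\item $\rc(C(X)\rtimes_\alpha G)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence (1)$\Leftrightarrow$(3) is \cite[Theorem~A]{KLTV}.

Assume (1). The action has the URP by Theorem~\ref{thm:KS}, hence the marker property by Lemma~\ref{lem:tower}, and hence dynamical comparison by Theorem~\ref{thm:Nar}. So (2) holds by Theorem~\ref{thm:KS}. The implication (2)$\Rightarrow$(4) is Proposition~\ref{prop:converse}.

Assume (4). The action has the marker property by Theorem~\ref{thm:marker}, and therefore the URP by Theorem~\ref{thm:Nar}. Its mean dimension is zero by Proposition~\ref{prop:mdim}, and Lemma~\ref{lem:sbp} gives (1).
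\end{proof}

In particular, among free actions of countably infinite abelian groups, conditions (1)--(3) depend only on the isomorphism class of the crossed product.

\newtheorem{cor}[thm]{Corollary}
\begin{cor}\label{cor:Z}
Let $\alpha$ be as in Theorem~\ref{thm:main}. If the Cuntz semigroup of $A=C(X)\rtimes_\alpha G$ is almost unperforated, and in particular if $A$ is $\cZ$-stable, then $\alpha$ is almost finite. If $G=\Z$ and $A$ is $\cZ$-stable, freeness need not be assumed.
\end{cor}

\begin{proof}
$\cZ$-stability implies almost unperforation by \cite[Theorem~4.5]{Rordam}. We deduce that $\rc(A)=0$, as in \cite[Corollary~4.6]{Rordam}. Suppose that $d_\mu(a)<d_\mu(b)$ for all $\mu$. By freeness, every nonzero quotient of $A$ is the crossed product of a nonempty closed invariant set \cite{Sierakowski}, and so it has a tracial state. Since no trace vanishes on $b$, this element is full. Hence every state on the Cuntz semigroup $W(A)$ normalized at $b$ is a positive multiple of a dimension function $d$. As $A$ is nuclear, the lower semicontinuous regularization of $d$ is some $d_\mu$. Thus
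\[
d((a-\e)_+)\le d_\mu(a)<d_\mu(b)\le d(b),\qquad\e>0.
\]
By \cite[Proposition~3.2]{Rordam} we get $(a-\e)_+\precsim b$ for all $\e>0$, that is, $a\precsim b$. Now apply Theorem~\ref{thm:main}.

For the last assertion, a periodic orbit of a homeomorphism gives a nonzero finite-dimensional representation of the crossed product, and a $\cZ$-stable algebra has none.
\end{proof}

\begin{remark}\label{rem:Z}
The converse of Corollary~\ref{cor:Z} fails without minimality. Let $(Y,T)$ be a Cantor minimal system, fix $y\in Y$, and put
\[
X=(Y\times\{0\})\cup\{(T^ny,(|n|+1)^{-1}):n\in\Z\},
\]
with the evident $\Z$-action. This action is free and $X$ is zero-dimensional, so all the conditions of Theorem~\ref{thm:main} hold. The isolated orbit gives an ideal isomorphic to the compact operators, so the crossed product is not $\cZ$-stable.
\end{remark}

\subsection{Actions of mean dimension zero}
Dranishnikov and Levin constructed a free isometric $\Z$-action which embeds in no cubical shift \cite{DL}. It has mean dimension zero, so by the embedding theorem of \cite{GQT} it does not have the marker property. Theorem~\ref{thm:marker} shows that its crossed product has positive radius of comparison, and so it is not $\cZ$-stable. For a torsion group, the Koopman argument and a standard Stiefel--Whitney class computation give an explicit and more extreme example.

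\begin{prop}\label{prop:example}
Let $m_j=j2^j$ and $X=\prod_{j\ge1}S^{m_j}$. Let the $j$-th generator $s_j$ of $G=\bigoplus_{\mathbb N}\Z/2\Z$ act antipodally on the $j$-th factor. This action is free, isometric for a weighted product metric, and of mean dimension zero, while $\rc(C(X)\rtimes G)=\infty$.
\end{prop}

\begin{proof}
The action is clearly free and isometric. For a given cover $\cU$, one cover by small balls refines every $\cU^W$, so the mean dimension is zero.

Fix $i\ge2$, and put $p=(1+u_{s_i})/2$ and $q=(1-p)\otimes1_i$. Then $d_\mu(p)=1/2$ and $d_\mu(q)=i/2$ for all $\mu$. It is enough to show that $p\not\precsim q$, since this gives $\rc(A)\ge(i-1)/2$.

Suppose otherwise. Then there is a column $v$ over $A_0$ with $\|v^*qv-p\|<1/2$, and we may assume that its coefficients depend only on the first $J\ge i$ coordinates. The function $\eta=(qv)\cdot1\colon X\to\C^i$ factors through $X_J=\prod_{j\le J}S^{m_j}$ and satisfies $\eta\circ s_i=-\eta$. Since $\kappa_\mu(p)1=1$, it is nonzero in $L^2(\mu)$ for every $\mu$. Put $G_J=\langle s_1,\dots,s_J\rangle$. The preimage in $X$ of a $G_J$-orbit in $X_J$ is closed and $G$-invariant, so it carries an invariant measure. Hence $\eta$ does not vanish identically on any $G_J$-orbit.

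Thus $x\mapsto(\eta(gx))_{g\in G_J}$ is a nowhere vanishing equivariant map from $X_J$ to the real representation consisting of $2i$ copies of each character $\chi$ of $G_J$ with $\chi(s_i)=-1$. The top Stiefel--Whitney class of the associated bundle over $X_J/G_J$ must therefore vanish. In
\[
H^*(X_J/G_J;\mathbb F_2)=\mathbb F_2[t_1,\dots,t_J]/(t_1^{m_1+1},\dots,t_J^{m_J+1}),
\]
this class is the $2i$-th power of the product of all linear forms that involve $t_i$. Order monomials lexicographically with $t_J>\dots>t_1$. No such form has leading variable $t_j$ with $j<i$, and at most $2^{j-1}$ of them have leading variable $t_j$ with $j\ge i$. So the leading monomial of the class involves only the $t_j$ with $j\ge i$, with exponents at most $i2^j\le m_j$. This monomial is nonzero in the quotient, a contradiction.
\end{proof}

\end{document}
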